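# Many-agent games against Nature: optimal convergence rates and a comparison principle without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $N$-particle Hamilton–Jacobi equations of robust control and of zero-sum mean-field games. The Hamiltonian is locally Lipschitz and need not be convex. Both the idiosyncratic and the common noise may depend on the state. We prove convergence at the optimal rate, which is $N^{-1/d}$ for Wasserstein-Lipschitz data in dimension $d\ge3$ and $N^{-1/2}$ for sufficiently regular data. On the torus we prove the comparison principle for the limiting second-order equation on Wasserstein space, which answers a question of Daudin, Jackson and Seeger on variable common noise. We then treat the convergence problem for potential robust mean-field games in the sense of Delarue and Lavigne, allowing arbitrary deviations by Nature.

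## 1. Introduction

Delarue and Lavigne [DL] study a population of agents facing an adversary, Nature, who distorts the probability measure at an entropic cost. They solve the mean-field problem and single out the passage from $N$ agents to the continuum as a remaining challenge. The difficulty is that Nature can correlate all the agents.

When Nature maximizes the social cost, the $N$-agent problem is governed by an Isaacs equation whose Hamiltonian is a difference of convex functions. Their question therefore leads to the convergence problem for non-convex Hamilton–Jacobi equations on Wasserstein space, which is the main subject of this paper.

### 1.1 Setting

Let $E$ be $\mathbb R^d$ or $\mathbb T^d$. Write $\langle\varphi,m\rangle=\int\varphi\,dm$, and $m_x=\frac1N\sum_i\delta_{x_i}$ for $x\in E^N$. A function on $E$ is called *smooth* if its derivatives of every positive order exist and are bounded. For an integer $k\ge1$ put
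$$[\varphi]_k=\max_{1\le j\le k}\|D^j\varphi\|_\infty,\qquad d_k(\mu,\nu)=\sup\{\langle\varphi,\mu-\nu\rangle:\ \varphi\text{ smooth},\ [\varphi]_k\le1\}.$$
Thus $d_1$ is the 1-Wasserstein distance and $d_k\le d_1$.

Let $\sigma(t,x)\in\mathbb R^{d\times d}$ and $a=\sigma\sigma^\top$. Let $\sigma^0(t,x)\in\mathbb R^{d\times d_0}$ have columns $\sigma^0_l$. Set
$$\mathcal L_NV=\tfrac12\sum_i\operatorname{tr}\big(a(t,x_i)D^2_{ii}V\big)+\tfrac12\sum_{l,i,j}\sigma_l^0(t,x_i)\cdot D^2_{ij}V\,\sigma_l^0(t,x_j).$$
We consider
$$-\partial_tV^N-\mathcal L_NV^N+\mathcal H\Big(t,\frac1N\sum_i\delta_{(x_i,\,ND_iV^N)}\Big)=0,\qquad V^N(T,x)=G(m_x).\tag{1.1}$$

For a vector field $v$, write $\mathcal H[t,m,v]=\mathcal H(t,(\mathrm{id},v)_\#m)$. The formal limit of (1.1) is
$$-\partial_tU-\mathfrak LU+\mathcal H\Big[t,m,\nabla_z\frac{\delta U}{\delta m}\Big]=0,\qquad U(T,\cdot)=G,\tag{1.2}$$
where, with $L_t=\frac12\operatorname{tr}((a+\sigma^0\sigma^{0\top})D^2)$,
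$$\mathfrak LU=\Big\langle L_t\frac{\delta U}{\delta m},m\Big\rangle+\frac12\sum_l\iint(\sigma^0_l(t,z)\cdot\nabla_z)(\sigma^0_l(t,z')\cdot\nabla_{z'})\frac{\delta^2U}{\delta m^2}(z,z')\,m(dz)\,m(dz').$$

We use the following assumptions.

**(A1)** The coefficients $\sigma,\sigma^0$ are bounded, Lipschitz in $t$, and smooth in $x$ uniformly in $t$. The matrix $a$ is uniformly positive definite.

**(A2)** $G$ is $L$-Lipschitz for $d_1$, with $L>0$. For each $R$ there is $K_R$ such that, for integrable random variables with $|p|,|p'|\le R$,
$$|\mathcal H(t,\mathrm{Law}(\xi,p))-\mathcal H(t',\mathrm{Law}(\xi',p'))|\le L(1+R)\,\mathbb E|\xi-\xi'|+K_R\big(|t-t'|+\mathbb E|p-p'|\big).$$

**(A3)** (Used only when $k\ge2$.) We have $\mathcal H(t,\pi)=\int H(t,x,p,m)\,\pi(dx,dp)$, where $m$ is the first marginal of $\pi$. On each set $\{|p|\le R\}$, the $(x,p)$-derivatives of $H$ of orders $1,\dots,k$ are continuous and bounded, and $H$ is uniformly $d_k$-Lipschitz in $m$. The function $G$ is $L$-Lipschitz for $d_k$.

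Fix $q>d$. Put $\omega(x)=(1+|x|^2)^{q/4}$ and $M(m)=\langle\omega^2,m\rangle^{1/2}$, with $M=1$ on the torus. Define
$$r_N=\begin{cases}N^{-k/d},&2k<d,\\ N^{-1/2}\sqrt{\log(1+N)},&2k=d,\\ N^{-1/2},&2k>d.\end{cases}$$

### 1.2 Previous results

*Convex Hamiltonians.* The first global algebraic rate is due to Cardaliaguet, Daudin, Jackson and Souganidis [CDJS]. Daudin, Delarue and Jackson [DDJ] obtained $N^{-1/2}$ for costs that are Lipschitz and semiconcave in a sufficiently negative Sobolev norm. They conjectured the rate $r_N$ for $k=1$.

Munoz [M] proved this conjecture on the torus, for uniformly convex separated Hamiltonians and constant noise coefficients. He also showed that the exponent improves to $4/7$ in that class when $d=1$. His proof constructs a competitor for a minimization problem and uses Jensen's inequality. For non-constant, possibly degenerate idiosyncratic noise, [CDJM] gives $N^{-1/(3d+19)}$.

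*Non-convex Hamiltonians.* Daudin, Jackson and Seeger [DJS] proved comparison, and convergence without a rate, on the torus with constant noise coefficients. For smooth data and constant common noise, viscosity methods give $N^{-1/(3d)}$ when $d\ge3$ [BEZ, BEHZ2]. Rates in the different regime of purely common noise are in [DJS2].

*Variable common noise.* In [DJS], equation (1.2) with variable common noise and non-zero idiosyncratic noise is called "an important open question, since it seems to require a genuinely infinite-dimensional version of Ishii's lemma". For control problems, uniqueness results with adapted notions of solution are in [ZTZ, BCE+]. The paper [BEHZ1] treats a state- and law-dependent common noise that can be straightened by a flow, as happens for a scalar noise in dimension one.

*Games against Nature.* In [DL], Nature's deviations are controlled for a surrogate reward, which is compared with the true reward only for product strategies. Convergence of equilibria is not addressed there.

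### 1.3 New results

**Theorem A (optimal rate).** *Let $k\ge1$. Assume (A1) and (A2), and also (A3) if $k\ge2$. There are a continuous $U:[0,T]\times\mathcal P_1(E)\to\mathbb R$ and a constant $C$ such that, for all $N,t,x,m$,*
$$|V^N(t,x)-U(t,m)|\le C\big(d_k(m_x,m)+M(m_x)\,r_N\big).$$
*The rate cannot be improved under these assumptions, except possibly for the logarithm when $d=2k\ge4$.*

To define viscosity solutions on the torus, we use ordinary smooth test functions. A *test function* is a continuous $\theta(t,m)$ with continuous $\partial_t\theta$, whose first two linear derivatives in $m$ are smooth in the space variables, all these derivatives being jointly continuous.

An upper semicontinuous $u$ is a *subsolution* if $u(T,\cdot)\le G$ and the left side of (1.2), evaluated on $\theta$, is $\le0$ at each local maximum of $u-\theta$ with $0<t<T$. Lower semicontinuous *supersolutions* are defined symmetrically.

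**Theorem B (comparison principle).** *Let $E=\mathbb T^d$ and assume (A1) and (A2). Every subsolution $u$ and every supersolution $w$ of (1.2) satisfy*
$$u\le U\le w\quad\text{on }(0,T]\times\mathcal P(\mathbb T^d).$$
*The function $U$ is the unique continuous viscosity solution.*

Here $d$ and $d_0$ are arbitrary, and the vector fields $\sigma^0_l$ need not commute.

**Theorem C**, stated in Section 5, concerns the game of [DL] in the potential case, with Nature's true reward.

- The values of approximate equilibria converge to $U$ at rate $r_N$.
- If the potential is also flat concave, the equilibria themselves converge to the robust mean-field equilibrium, with a rate.
- Without flat concavity this last statement can fail, even when the mean-field equilibrium is unique.

We do not treat degenerate idiosyncratic noise, controlled or law-dependent volatilities, or non-potential games against Nature.

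### 1.4 Method

We compare $V^N$ directly with $V^{N'}$. A bounded change of drift replaces the gradients of both solutions by any chosen vector field $v$. This leaves two terms: a difference of Hamiltonians, and the flux of the drifts against $v$.

We choose $v$ by a no-regret rule, as a mixture of gradients of test functions transported backward from all later times. The flux then cancels the distance between the two empirical measures at all those times, up to a martingale of size $r_N$. Parabolic smoothing makes $v$ regular enough for these distances to absorb the difference of Hamiltonians.

The construction draws on the extremal aiming of Krasovskii and Subbotin [KS] and on the exponential weights algorithm [CL]. A Duhamel decomposition, a martingale bound independent of the particle positions, and the kernel $(s-t)^{-1/2}$ are also central in [M]. Particle approximations were used to prove uniqueness for control problems in [CGKPR].

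## 2. Four estimates

Constants $C$ depend only on $d,d_0,k,q,T$ and the data. In Sections 2 and 3 we work on $\mathbb R^d$. For the torus, take the data and test functions periodic and start the particles in $[0,1)^d$.

### 2.1 The gradient bound

**Lemma 1.** *Equation (1.1) has a unique solution in $C^{1,2}([0,T)\times E^N)\cap C([0,T]\times E^N)$ with bounded gradient. It satisfies $|ND_iV^N|\le R_0$, with $R_0$ independent of $N$.*

*Proof.* Uniqueness follows by linearization and the maximum principle. Let $R(t)$ solve
$$-R'=C_*R+L(1+R),\qquad R(T)=L,$$
where $C_*$ is fixed below. In $\mathcal H$, project each momentum onto the ball of radius $R(t)$. The resulting nonlinearity is globally Lipschitz, with constant $L(1+R(t))/N$ in each $x_i$. Standard parabolic theory [LSU] gives a classical solution $V$ with bounded gradient.

It suffices to show that $u=ND_iV$ satisfies $|u|\le R(t)$. By mollification we may assume that the terminal datum and the nonlinearity are smooth in $(x,p)$.

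Write $\mathcal L_N=\frac12\operatorname{tr}(\Sigma\Sigma^\top D^2)$. Only the $i$-th block row of $\Sigma$ depends on $x_i$. Differentiating the equation therefore gives
$$|(-\partial_t-\mathcal L_N+b\cdot D)u|\le C_1|\Sigma^\top Du|+L(1+R(t)),$$
with $b$ bounded and $C_1$ independent of $N$. Hence
$$(-\partial_t-\mathcal L_N+b\cdot D)\tfrac12|u|^2\le\tfrac12C_1^2|u|^2+L(1+R(t))|u|.$$
With $C_*=C_1^2/2$, the function $R(t)^2/2$ solves the corresponding equality. The maximum principle concludes. ∎

To *truncate at level $R$* means to replace $p$ by $\chi(p)$ in $\mathcal H$, where $\chi$ is smooth, compactly supported, and equal to the identity on $\{|p|\le R\}$. After truncation there is a constant $K$ with
$$|\mathcal H(t,\mathrm{Law}(\xi,p))-\mathcal H(t,\mathrm{Law}(\xi',p'))|\le K\,\mathbb E\big[|\xi-\xi'|+|p-p'|\big].\tag{2.1}$$
Under (A3), we enlarge $K$ so that it also bounds the derivatives and the $d_k$-Lipschitz constant of the truncated $H$. Truncation at level $R_0$ does not change $V^N$. We assume it has been made until the end of Section 3.

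### 2.2 Smoothing conditional on the common noise

Let $X^{t,x}$ solve
$$dX_s=\sigma(s,X_s)\,dW_s+\sigma^0(s,X_s)\,dW^0_s,\qquad X_t=x,\tag{2.2}$$
and let $J_s=D_xX_s^{t,x}$. For a function $\varphi$ and a vector field $u$, set
$$P_{t,s}\varphi(x)=\mathbb E[\varphi(X_s^{t,x})\mid W^0],\qquad \mathsf T_{t,s}u(x)=\mathbb E[J_s^\top u(X_s^{t,x})\mid W^0].$$
Then $\nabla P_{t,s}\varphi=\mathsf T_{t,s}\nabla\varphi$. Both operators depend only on the increments of $W^0$ on $[t,s]$.

We use three standard facts ([Ku]; [Nu, §§1.5, 2.2, 2.3]).

- The flow and its $x$-derivatives have versions continuous in $(t,s,x)$, whose local suprema have all moments.
- The variables $X_s^{t,x}-x$, their $x$-derivatives, and $J_s^{-1}$ are bounded in every Malliavin–Sobolev space $\mathbb D^{n,p}$, uniformly in $(t,s,x)$.
- The Skorokhod integral is continuous from $\mathbb D^{n+1,p}(L^2)$ to $\mathbb D^{n,p}$ for $1<p<\infty$.

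Let $u_{\xi,l}(y)=\omega(y)e^{i\xi\cdot y}\mathbf e_l$, where $(\mathbf e_l)$ is the standard basis. Write $\|\cdot\|_2$ for the $L^2(\mathbb P)$ norm.

**Lemma 2.** *There is $C_0\ge1$ such that the following hold for every finite family $\Phi$ of smooth functions, every $x$, $\tau=s-t>0$, and $1\le j\le k$:*

(a) $\big\|\max_\Phi|\nabla P_{t,s}\varphi(x)|\big\|_2\le C_0\tau^{-1/2}\max_\Phi\|\varphi\|_\infty$.

(b) $\big\|\max_\Phi|D^jP_{t,s}\varphi(x)|\big\|_2+\tau^{1/2}\big\|\max_\Phi|D^{j+1}P_{t,s}\varphi(x)|\big\|_2\le C_0\max_\Phi[\varphi]_j$.

(c) $\|\mathsf T_{t,s}u_{\xi,l}(x)\|_2\le C_0\,\omega(x)(1+\tau|\xi|^2)^{-1}$.

*Proof.* We integrate by parts in $W$ alone, as in the partial Malliavin calculus [KuS]. The Malliavin derivative of $X_s$ in $W$ at time $r$ is $J_sJ_r^{-1}\sigma(r,X_r)$. So the derivative of $X_s$ in the direction
$$h_r=\tau^{-1}\sigma(r,X_r)^{-1}J_rJ_s^{-1}\mathbf e_l,\qquad t\le r\le s,$$
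is $\mathbf e_l$. Functionals of $W^0$ have derivative zero in this direction. Let $I_l(F)$ be the Skorokhod integral of $Fh$. Then
$$\mathbb E[\partial_l\varphi(X_s)F\mid W^0]=\mathbb E[\varphi(X_s)I_l(F)\mid W^0],\qquad\|I_l(F)\|_{\mathbb D^{n,p}}\le C\tau^{-1/2}\|F\|_{\mathbb D^{n+1,2p}}.$$
The weight $I_l(F)$ does not depend on $\varphi$, so the resulting bounds are uniform over $\Phi$.

By the chain rule, $D^jP_{t,s}\varphi$ is a sum of terms $\mathbb E[D^n\varphi(X_s)F\mid W^0]$, where $1\le n\le j$ and $F$ is a polynomial in derivatives of the flow. This gives the first bound in (b). One integration by parts in the top-order term gives (a) and the second bound in (b).

For (c), write $(1+\tau|\xi|^2)e^{i\xi\cdot y}=(1-\tau\Delta_y)e^{i\xi\cdot y}$. Integrate by parts twice with $F=\omega(X_s)J_s^\top\mathbf e_l$, whose $\mathbb D^{n,p}$ norms are at most $C\omega(x)$. ∎

### 2.3 Fluctuations under arbitrary bounded drifts

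Work on a Wiener space, with filtration $(\mathcal F_t)$, carrying $W^0,W^1,\dots,W^N$ and possibly further independent Brownian motions. Let $X^i$ solve (2.2) from $(t_0,x_i)$ with $W=W^i$, and let $\mu_t=m_{X_t}$.

Let $\alpha^i$ be progressively measurable with $|\alpha^i|\le K$. Let $\mathbb Q$ be a measure obtained by Girsanov's theorem that makes
$$\widetilde W^i=W^i-\int_{t_0}^{\cdot}\sigma(t,X^i_t)^{-1}\alpha^i_t\,dt$$
Brownian motions. The further Brownian motions may also receive bounded drifts, but $W^0$ receives none.

Under $\mathbb Q$, the increments of $W^0$ after $t$ remain independent of $\mathcal F_t$. Hence Lemma 2 applies conditionally on $\mathcal F_t$ at $x=X^i_t$. Girsanov's theorem in the enlarged filtration $\mathcal G_t=\mathcal F_t\vee\sigma(W^0)$ shows that the $\widetilde W^i$ are independent $(\mathcal G_t)$-Brownian motions under $\mathbb Q$.

The Clark–Ocone formula, conditional on $W^0$, gives
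$$\varphi(X^i_s)=P_{t_0,s}\varphi(x_i)+\int_{t_0}^s\nabla P_{t,s}\varphi(X^i_t)\cdot\sigma(t,X^i_t)\,dW^i_t.$$
Averaging over $i$, we get
$$\langle\varphi,\mu_s\rangle=\langle P_{t_0,s}\varphi,m_x\rangle+\int_{t_0}^s\frac1N\sum_i\alpha^i_t\cdot\nabla P_{t,s}\varphi(X^i_t)\,dt+Z^X_s(\varphi),\tag{2.3}$$
where
$$Z^X_s(\varphi)=\frac1N\sum_i\int_{t_0}^s\mathsf T_{t,s}\nabla\varphi(X^i_t)\cdot\sigma(t,X^i_t)\,d\widetilde W^i_t.$$

**Lemma 3.** *For every finite family $\Phi$ of smooth functions with $[\varphi]_k\le1$,*
$$\mathbb E^{\mathbb Q}\max_\Phi|Z^X_s(\varphi)|\le C\,M(m_x)\,r_N.$$
*The constant does not depend on $\Phi$, on $s$, or on the drifts.*

*Proof.* Let $\varepsilon=N^{-1/d}$. Take $\rho\in C_c^\infty$ with integral one and vanishing moments of orders $1,\dots,k-1$. Put $\varphi_\varepsilon=\varphi*\rho_\varepsilon$. Then
$$\|\varphi-\varphi_\varepsilon\|_\infty\le C\varepsilon^k,\qquad\|D^j\varphi_\varepsilon\|_\infty\le C_j\,\varepsilon^{-(j-k)_+}\quad(j\ge1).$$
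Solving (2.3) for $Z^X_s$ and using Lemma 2(a) gives
$$\mathbb E^{\mathbb Q}\max_\Phi|Z^X_s(\varphi-\varphi_\varepsilon)|\le C\varepsilon^k\le Cr_N.$$

For the smooth part, write $\nabla\varphi_\varepsilon(y)/\omega(y)=\int\hat g(\xi)e^{i\xi\cdot y}d\xi$. Since $q>d$, the function $1/\omega$ and all its derivatives are in $L^2$. So $\nabla\varphi_\varepsilon/\omega$ has $H^{k-1}$ norm at most $C$ and $H^{k-1+d}$ norm at most $C\varepsilon^{-d}$. It follows that
$$\int|\hat g|^2\varpi\,d\xi\le C,\qquad\text{where }\varpi(\xi)=(1+|\xi|)^{2k-2}(1+\varepsilon|\xi|)^{2d}.$$

Define $Z_{\xi,l}$ like $Z^X_s(\varphi)$, with $u_{\xi,l}$ in place of $\nabla\varphi$. We have $\mathbb E^{\mathbb Q}\omega(X^i_t)^2\le C\omega(x_i)^2$. Itô's isometry and Lemma 2(c) give
$$\mathbb E^{\mathbb Q}|Z_{\xi,l}|^2\le\frac{CM(m_x)^2}{N}\int_0^T\frac{d\tau}{(1+\tau|\xi|^2)^2}\le\frac{CM(m_x)^2}{N(1+|\xi|)^2}.$$
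By the stochastic Fubini theorem, $Z^X_s(\varphi_\varepsilon)=\sum_l\int\hat g_lZ_{\xi,l}\,d\xi$. By Cauchy–Schwarz, its square is at most $C\sum_l\int|Z_{\xi,l}|^2\varpi^{-1}d\xi$, which does not depend on $\varphi$. Therefore
$$\mathbb E^{\mathbb Q}\max_\Phi|Z^X_s(\varphi_\varepsilon)|^2\le\frac{CM(m_x)^2}{N}\int\frac{d\xi}{(1+|\xi|)^{2k}(1+\varepsilon|\xi|)^{2d}}\le CM(m_x)^2r_N^2.\qquad∎$$

The same argument gives the classical bound
$$\mathbb E\,d_k(m^N,m)^2\le C_m\,r_N^2\tag{2.4}$$
for the empirical measure $m^N$ of $N$ independent samples from a law $m$ with all moments. Indeed, normalize $\varphi(0)=0$ and expand $\varphi_\varepsilon/((1+|y|^2)^{1/2}\omega)$ in Fourier modes. This function is bounded in $H^k$ and is $O(\varepsilon^{-d})$ in $H^{k+d}$. Each weighted mode has empirical variance $O(1/N)$, so the same integral appears.

### 2.4 Absorbing the Hamiltonian

Given $\kappa>0$ and $0<A_1\le\dots\le A_k$, define
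$$\lambda(s)=(T-s)^{-1/2}e^{\kappa(T-s)},\qquad\Lambda(ds)=\lambda(s)\,ds+\delta_T(ds).$$
Define classes of smooth functions by
$$\mathcal C_T=\{[\varphi]_k\le L\},\qquad\mathcal C_s=\{\|D^j\varphi\|_\infty\le A_j,\ 1\le j\le k\}\quad(s<T),$$
and put $\|\mu-\nu\|_s=\sup_{\varphi\in\mathcal C_s}\langle\varphi,\mu-\nu\rangle$.

Normalized by $\varphi(0)=0$, these classes are totally bounded for the norm $\sup|\varphi|/\omega^2$, by Arzelà–Ascoli. So for every $\delta>0$ there are finite sets $\Phi_s\subset\mathcal C_s$, the same for all $s<T$, with
$$\|\mu-\nu\|_s\le\max_{\Phi_s}\langle\varphi,\mu-\nu\rangle+\delta\langle\omega^2,\mu+\nu\rangle.\tag{2.5}$$
On the torus the last term can be replaced by $\delta$.

Call a vector field *$t$-admissible* if it has the form
$$v(z)=\int_{[t,T]}\mathbb E\Big[\sum_{\varphi\in\Phi_s}w^s(\varphi)\,\nabla P_{t,s}\varphi(z)\Big]\Lambda(ds).$$
Here $w^s$ is a probability vector on $\Phi_s$ that depends measurably on $s$ and on the increments of $W^0$ after $t$.

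**Lemma 4.** *One can choose $\kappa,A_1,\dots,A_k$, independently of the sets $\Phi_s$, so that for all $t<T$, all $t$-admissible $v$ and all $\mu,\nu\in\mathcal P_1$,*
$$|\mathcal H[t,\mu,v]-\mathcal H[t,\nu,v]|\le\lambda(t)\,\|\mu-\nu\|_t.$$
*Moreover $\|v\|_\infty\le C_0\big(L+A_1\int_t^T\lambda\big)$.*

*Proof.* Let $I(t)=\int_t^T(s-t)^{-1/2}\lambda(s)\,ds$ and $\tau=T-t$. Then
$$I(t)=e^{\kappa\tau}\int_0^\tau z^{-1/2}(\tau-z)^{-1/2}e^{-\kappa z}\,dz\le\pi e^{\kappa T}.$$
Splitting the integral at $\tau/2$ bounds it by $\sqrt{2\pi/(\kappa\tau)}+2e^{-\kappa\tau/2}\le5(\kappa\tau)^{-1/2}$. Hence $I(t)\le5\kappa^{-1/2}\lambda(t)$.

Lemma 2(b) gives the bound on $\|v\|_\infty$, and also
$$\|D^jv\|_\infty\le C_0L\tau^{-1/2}+C_0A_jI(t),\qquad1\le j\le k.$$
For $j<k$, the first term can be replaced by $C_0L$. Take $\kappa=(10KC_0)^2$. Then
$$K\|D^jv\|_\infty\le(KC_0L+\tfrac12A_j)\lambda(t)\quad(j\le k),\qquad\|D^jv\|_\infty\le C_0(L+\pi e^{\kappa T}A_j)\quad(j<k).\tag{2.6}$$
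Note also that $1\le\sqrt T\lambda(t)$.

If $k=1$, then (2.1) bounds the difference of Hamiltonians by $K(1+\|Dv\|_\infty)\,d_1(\mu,\nu)$. So $A_1=2K(\sqrt T+C_0L)$ works.

If $k\ge2$, put $h(z)=H(t,z,v(z),\mu)$. Then
$$\mathcal H[t,\mu,v]-\mathcal H[t,\nu,v]\le\langle h,\mu-\nu\rangle+Kd_k(\mu,\nu)=\sup_{[\varphi]_k\le1}\langle h+K\varphi,\mu-\nu\rangle.$$
By the chain rule, $\|D^jh\|_\infty$ is at most $K\|D^jv\|_\infty$ plus a fixed polynomial in $\|Dv\|_\infty,\dots,\|D^{j-1}v\|_\infty$. By (2.6),
$$\|D^jh\|_\infty+K\le(\tfrac12A_j+B_j)\lambda(t),$$
where $B_j$ depends only on the data and on $A_1,\dots,A_{j-1}$. Choose $A_j=\max(A_{j-1},2B_j)$ inductively, with $A_0=0$. Every mollification of $h+K\varphi$ by a probability kernel then lies in $\lambda(t)\mathcal C_t$. This proves one inequality. Exchanging $\mu$ and $\nu$ gives the other. ∎

## 3. Proof of Theorem A

For $\varepsilon>0$ and $\mathbf r\in\mathbb R^n$, let $S(\mathbf r)=\varepsilon\log\sum_je^{\mathbf r_j/\varepsilon}$. Its gradient is a probability vector, and $\varepsilon D^2S$ is the covariance form of that vector. Hence
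$$\max\mathbf r\le S(\mathbf r)\le\max\mathbf r+\varepsilon\log n,\qquad|D^2S(b,b')|\le\varepsilon^{-1}|b|_\infty|b'|_\infty.\tag{3.1}$$

**Proposition 5.** *For all $t_0$, $x\in E^N$ and $y\in E^{N'}$,*
$$|V^N(t_0,x)-V^{N'}(t_0,y)|\le C\big(d_k(m_x,m_y)+M(m_x)r_N+M(m_y)r_{N'}\big).$$

*Proof.* We may assume $t_0<T$. Let $X^1,\dots,X^N$ and $Y^1,\dots,Y^{N'}$ solve (2.2) from $x$ and $y$, with the same $W^0$ and with $N+N'$ independent idiosyncratic noises. Let $\mu_t,\nu_t$ be their empirical measures. Fix $\delta,\varepsilon,h>0$, and sets $\Phi_s$ as in (2.5).

**Step 1: replacing the gradients by a vector field.** Let $v_t(\cdot)$ be a bounded, progressively measurable vector field. Put $p^i=ND_iV^N(t,X_t)$ and $v^i=v_t(X^i_t)$. With the convention $0/0=0$, define
$$\alpha^i_t=\frac{\mathcal H[t,\mu_t,v_t]-\mathcal H\big(t,\frac1N\sum_j\delta_{(X^j_t,p^j)}\big)}{\frac1N\sum_j|p^j-v^j|}\cdot\frac{p^i-v^i}{|p^i-v^i|}.\tag{3.2}$$
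By (2.1), $|\alpha^i_t|\le K$, and
$$\mathcal H\Big(t,\frac1N\sum_i\delta_{(X^i_t,p^i)}\Big)+\frac1N\sum_i\alpha^i_t\cdot p^i=\mathcal H[t,\mu_t,v_t]+\frac1N\sum_i\alpha^i_t\cdot v^i.$$
Define $\beta^j_t$ in the same way from $V^{N'}$ and $Y$, using the same $v_t$. Let $\mathbb Q$ be the Girsanov measure under which $X^i$ has drift $\alpha^i$ and $Y^j$ has drift $\beta^j$. Define the flux against a vector field $u$ by
$$\mathfrak j_t(u)=\frac1N\sum_i\alpha^i_t\cdot u(X^i_t)-\frac1{N'}\sum_j\beta^j_t\cdot u(Y^j_t).$$
Itô's formula and (1.1) give the identity
$$V^N(t_0,x)-V^{N'}(t_0,y)=\mathbb E^{\mathbb Q}\Big[G(\mu_T)-G(\nu_T)+\int_{t_0}^T\big(\mathcal H[t,\nu_t,v_t]-\mathcal H[t,\mu_t,v_t]-\mathfrak j_t(v_t)\big)dt\Big].\tag{3.3}$$

**Step 2: choosing the field.** For $t_0\le t\le s\le T$ and $\varphi\in\Phi_s$, define the score
$$\mathbf r^s_t(\varphi)=\langle P_{t_0,s}\varphi,m_x-m_y\rangle+\int_{t_0}^t\mathfrak j_u(\nabla P_{u,s}\varphi)\,du.$$
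It is $\mathcal G_t$-measurable. Let $\underline t$ be the last point of the grid $t_0+h\mathbb Z$ not exceeding $t$. Set
$$w^s_t=\nabla S(\mathbf r^s_{\underline t}),\qquad v_t(z)=\int_{[t,T]}\mathbb E\Big[\sum_{\varphi\in\Phi_s}w^s_t(\varphi)\nabla P_{t,s}\varphi(z)\,\Big|\,\mathcal F_t\Big]\Lambda(ds).$$
The conditional expectation integrates out the increments of $W^0$ after $t$. It is therefore the same under $\mathbb P$ and $\mathbb Q$, and it has a progressively measurable version. For each fixed past, $v_t$ is $t$-admissible.

This definition is not circular. On each grid interval, $v_t$ uses the drifts only on earlier intervals, and (3.2) then defines the drifts on the current interval. The processes $X,Y$ are fixed throughout, and only the measure depends on the drifts.

Apply Lemma 4 in (3.3), together with $G(\mu_T)-G(\nu_T)\le\|\mu_T-\nu_T\|_T$. Since $\mathfrak j_t$ is $\mathcal F_t$-measurable, the conditional expectation in $\mathfrak j_t(v_t)$ can be removed. Fubini's theorem gives
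$$V^N(t_0,x)-V^{N'}(t_0,y)\le\int_{[t_0,T]}\mathbb E^{\mathbb Q}\Big[\|\mu_s-\nu_s\|_s-\int_{t_0}^sw^s_t\cdot\dot{\mathbf r}^s_t\,dt\Big]\Lambda(ds).\tag{3.4}$$

**Step 3: the regret bound.** Fix $s$. By the chain rule,
$$\int_{t_0}^s\nabla S(\mathbf r^s_t)\cdot\dot{\mathbf r}^s_t\,dt=S(\mathbf r^s_s)-S(\mathbf r^s_{t_0}).$$
Replacing $\nabla S(\mathbf r^s_t)$ by $w^s_t$ changes the left side by at most $\frac h\varepsilon\int_{t_0}^s|\dot{\mathbf r}^s_t|_\infty^2dt$. This follows from (3.1) and Cauchy–Schwarz on each grid interval. Lemma 2(b) gives $\mathbb E^{\mathbb Q}|\dot{\mathbf r}^s_t|_\infty^2\le C$. Therefore
$$\mathbb E^{\mathbb Q}\int_{t_0}^sw^s_t\cdot\dot{\mathbf r}^s_t\,dt\ge\mathbb E^{\mathbb Q}\max\mathbf r^s_s-\mathbb E^{\mathbb Q}\max\mathbf r^s_{t_0}-\varepsilon\log|\Phi_s|-\frac{Ch}\varepsilon.\tag{3.5}$$

**Step 4: the initial and final scores.** Let $\varphi^*$ be a $W^0$-measurable maximizer of $\mathbf r^s_{t_0}$. By Lemma 2(b), $[\mathbb E P_{t_0,s}\varphi^*]_k\le C$. Hence
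$$\mathbb E^{\mathbb Q}\max\mathbf r^s_{t_0}=\langle\mathbb EP_{t_0,s}\varphi^*,m_x-m_y\rangle\le Cd_k(m_x,m_y).\tag{3.6}$$
By (2.3), $\mathbf r^s_s(\varphi)=\langle\varphi,\mu_s-\nu_s\rangle-Z^X_s(\varphi)+Z^Y_s(\varphi)$. So (2.5) and Lemma 3 give
$$\mathbb E^{\mathbb Q}\max\mathbf r^s_s\ge\mathbb E^{\mathbb Q}\|\mu_s-\nu_s\|_s-C\big(M(m_x)r_N+M(m_y)r_{N'}\big)-C\delta\big(M(m_x)^2+M(m_y)^2\big).\tag{3.7}$$

Insert (3.5)–(3.7) into (3.4). The terms $\mathbb E^{\mathbb Q}\|\mu_s-\nu_s\|_s$ cancel, and $\Lambda$ is finite. Let $h\to0$, then $\varepsilon\to0$, then $\delta\to0$. Exchanging the two systems gives the absolute value. ∎

**The limit.** Let $M(m)<\infty$. Choose $y^n\in E^n$ with $d_1(m_{y^n},m)\to0$ and $M(m_{y^n})$ bounded, for example a typical independent sample. By Proposition 5, $V^n(t,y^n)$ is Cauchy uniformly in $t$, and its limit $U(t,m)$ does not depend on the choice of $y^n$.

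Passing to the limit in Proposition 5 gives the estimate of Theorem A. It also shows that $U$ is continuous in $t$ and $d_k$-Lipschitz in $m$. These statements extend to $\mathcal P_1$ by density. By Lemma 1 and the symmetry of $V^N$, each $U(t,\cdot)$ is $R_0$-Lipschitz for $d_1$.

**Optimality.** On $\mathbb R^d$, take $\mathcal H=0$, $\sigma=I$, $\sigma^0=0$ and $T=1$. Let $G=d_k(\cdot,\mathfrak n)$, where $\mathfrak n$ is the standard Gaussian law. Then $V^N(0,0)=\mathbb Ed_k(\mathfrak n^N,\mathfrak n)$ and $U(0,\delta_0)=0$. There are three lower bounds.

- Testing with a coordinate function gives $cN^{-1/2}$.
- Divide $[0,1]^d$ into at least $2N$ equal cubes of side comparable to $N^{-1/d}$. At least half contain no sample point. Placing a bump of height $cN^{-k/d}$ in each empty cube gives $c'N^{-k/d}$.
- For $d=2$ and $k=1$, apply the Gaussian distribution function to each coordinate. This Lipschitz map produces a uniform sample of the square, whose expected $d_1$-error is at least $c\sqrt{\log N/N}$ by [AKT].

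This completes the proof of Theorem A. ∎

## 4. Proof of Theorem B

Here $E=\mathbb T^d$ and $k=1$. It suffices to prove $u\le U$. The inequality for supersolutions then follows by changing the signs of the solution, the momentum and the Hamiltonian.

We find $\tau_0>0$ with the following property. If $u(t_2,\cdot)\le U(t_2,\cdot)$ for some $t_2\in(0,T]$, then $u\le U$ on $(t_1,t_2]$, where $t_1=(t_2-\tau_0)_+$. Iterating from $t_2=T$ gives the result.

Apply Section 2.4 with horizon $t_2$, with $R_0$ in place of $L$, and with $\mathcal H$ truncated at level $C_0(R_0+1)$. The constants $\kappa,A_1$ can be chosen independently of $t_2\le T$. Choose $\tau_0$ so that $2A_1e^{\kappa T}\sqrt{\tau_0}\le1$. For $t\in[t_1,t_2)$, every $t$-admissible field is then bounded by $C_0(R_0+1)$. Hence Lemma 4 holds on this interval for the original, untruncated $\mathcal H$.

**Step 1: a smooth barrier.** Fix $\delta,\varepsilon>0$ and sets $\Phi_s$ as in (2.5). For a finite signed measure $f$, put
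$$F_s(t,f)=\mathbb E\,S\big((\langle P_{t,s}\varphi,f\rangle)_{\varphi\in\Phi_s}\big),\qquad\Psi(t,f)=\int_{[t,t_2]}F_s(t,f)\,\Lambda(ds).$$
Write $\mathbf p(z)=(P_{t,s}\varphi(z))_{\varphi\in\Phi_s}$. The first two derivatives of $F_s$ in $f$ are $\mathbb E[\nabla S\cdot\mathbf p(z)]$ and $\mathbb E[D^2S(\mathbf p(z),\mathbf p(z'))]$. They are smooth in $z,z'$, with bounded and jointly continuous derivatives. In particular,
$$\nabla_z\frac{\delta\Psi}{\delta f}(t,f)\text{ is }t\text{-admissible},\qquad\Big|\nabla_z\nabla_{z'}\frac{\delta^2\Psi}{\delta f^2}\Big|\le\frac C\varepsilon.\tag{4.1}$$

Extend $\mathfrak L$ to functions of signed measures by the same formula. We claim that $\partial_tF_s+\mathfrak LF_s=0$.

Define $f_r$ by $\langle\varphi,f_r\rangle=\langle P_{t,r}\varphi,f\rangle$. Conditioning Itô's formula on $W^0$ gives
$$d\langle\varphi,f_r\rangle=\langle L_r\varphi,f_r\rangle\,dr+\sum_l\langle\sigma^0_l\cdot\nabla\varphi,f_r\rangle\,dW^{0,l}_r.$$
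By the flow property, $P_{t,s}=P_{t,t+h}P_{t+h,s}$, and the two factors are independent. Freeze the second factor and apply Itô's formula to $r\mapsto S((\langle P_{t+h,s}\varphi,f_r\rangle)_\varphi)$ on $[t,t+h]$. This yields
$$F_s(t,f)-F_s(t+h,f)=\mathbb E\int_t^{t+h}\big(\mathfrak L_rF_s(t+h,\cdot)\big)(f_r)\,dr,$$
where $\mathfrak L_r$ has its coefficients evaluated at time $r$. Divide by $h$ and let $h\to0$. The right time derivative of $F_s$ is the continuous function $-\mathfrak LF_s$, which proves the claim.

Now let $f=\mu-\nu$ be a difference of probability measures. From (2.5), (3.1) and the argument for (3.6),
$$-\partial_t\Psi-\mathfrak L\Psi=\lambda(t)F_t(t,f)\ge\lambda(t)\big(\|f\|_t-\delta\big),\tag{4.2}$$
$$\Psi(t_2,f)\ge R_0d_1(\mu,\nu)-\delta,\qquad\Psi(t,f)\le C\big(d_1(\mu,\nu)+\varepsilon\max_s\log|\Phi_s|\big).\tag{4.3}$$

**Step 2: comparison with $V^N$.** For $\gamma>0$, define
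$$\Theta(t,m,x)=V^N(t,x)+\Psi(t,m-m_x)+\delta\Big(1+\int_t^{t_2}\lambda\Big)+\frac\gamma{t-t_1}.$$
We show that $u(t,m)\le\Theta(t,m,x)$ on $(t_1,t_2]\times\mathcal P(E)\times E^N$ for all large $N$.

Suppose not. By compactness, $u-\Theta$ has a positive maximum at some $(\bar t,\bar m,\bar x)$ with $\bar t>t_1$. Theorem A gives
$$u(t_2,m)-V^N(t_2,x)\le R_0d_1(m,m_x)+Cr_N.$$
By (4.3), this rules out $\bar t=t_2$ once $Cr_N<\gamma/T$.

At the maximum point, put $f=\bar m-m_{\bar x}$, $\phi=\delta\Psi/\delta f$, $v=\nabla\phi$ and $B=\delta^2\Psi/\delta f^2$. We regard $B$ as a bilinear form on distributions. Since $\bar x$ minimizes $\Theta(\bar t,\bar m,\cdot)$,
$$D_x\Theta=0,\qquad D_x^2\Theta\ge0,\qquad\text{and so}\quad ND_iV^N(\bar t,\bar x)=v(\bar x_i).\tag{4.4}$$

**Step 3: a test function that follows the common noise.** This step replaces Ishii's lemma. At time $\bar t$, set
$$e_l=-\operatorname{div}(\sigma^0_l\bar m),\qquad e_l'=-\operatorname{div}(\sigma^0_lm_{\bar x}),\qquad\xi_l=(\sigma^0_l(\bar t,\bar x_i))_{i\le N}.$$
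Multiplying $\sigma^0$ on the right by a constant orthogonal matrix changes neither $\mathfrak L$ nor $\mathcal L_N$. We may therefore assume that $e_1,\dots,e_n$ are linearly independent distributions and that $e_l=0$ for $l>n$.

Choose smooth functions $\chi_1,\dots,\chi_n$ dual to $e_1,\dots,e_n$, and put
$$x(m)=\bar x+\sum_{l\le n}\langle\chi_l,m-\bar m\rangle\,\xi_l,\qquad\theta(t,m)=\Theta(t,m,x(m)).$$
Then $\theta$ is a test function near $(\bar t,\bar m)$, and $u-\theta$ has a maximum there. By (4.4), $\delta\theta/\delta m=\phi$ at that point.

Let $\mathsf q_l$ be the second derivative of $\Theta$ in $(m,x)$ in the direction $(e_l,\xi_l)$. Explicitly,
$$\mathsf q_l=D^2V^N(\xi_l,\xi_l)+B(e_l-e_l',e_l-e_l')-\langle D^2\phi(\sigma^0_l,\sigma^0_l),m_{\bar x}\rangle.$$
For $l\le n$, we have $\frac{\delta^2\theta}{\delta m^2}(e_l,e_l)=\mathsf q_l$. For $l>n$, we have $\frac{\delta^2\theta}{\delta m^2}(e_l,e_l)=0$ and $\mathsf q_l=D^2_x\Theta(\xi_l,\xi_l)\ge0$. Hence
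$$\mathfrak L\theta\le\langle L_{\bar t}\phi,\bar m\rangle+\tfrac12\sum_{l\le d_0}\mathsf q_l.$$
By (4.4) and (4.1), we also have
$$0\le\tfrac12\sum_i\operatorname{tr}(aD^2_{ii}\Theta)\le\tfrac12\sum_i\operatorname{tr}(aD^2_{ii}V^N)-\tfrac12\langle\operatorname{tr}(aD^2\phi),m_{\bar x}\rangle+\frac C{\varepsilon N}.$$
Add these two inequalities and use $e_l-e_l'=-\operatorname{div}(\sigma^0_lf)$. The result is
$$\mathfrak L\theta\le\mathcal L_NV^N+\mathfrak L\Psi+\frac C{\varepsilon N}.\tag{4.5}$$

**Step 4: conclusion.** The subsolution inequality, together with (4.5), (1.1), (4.4) and (4.2), gives
$$0\ge\mathcal H[\bar t,\bar m,v]-\mathcal H[\bar t,m_{\bar x},v]+\lambda(\bar t)\|f\|_{\bar t}+\frac\gamma{T^2}-\frac C{\varepsilon N}.$$
By (4.1) and Lemma 4, the right side is at least $\gamma/T^2-C/(\varepsilon N)$. This is positive for large $N$, a contradiction.

Thus $u\le\Theta$. Choose $x^N$ with $m_{x^N}\to m$ and use (4.3). Let $N\to\infty$, then $\varepsilon\to0$, then $\delta,\gamma\to0$. This gives $u\le U$ on $(t_1,t_2]$.

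**Step 5: $U$ is a solution.** Suppose $U-\theta$ has a local maximum at $(\bar t,\bar m)$ with $0<\bar t<T$. Add $|t-\bar t|^2+\|m-\bar m\|^4$ to $\theta$, where $\|f\|^2=\sum_{j\in\mathbb Z^d}e^{-|j|^2}|\hat f(j)|^2$. This makes the maximum strict without changing the derivatives that enter (1.2).

By Theorem A, $V^N(t,x)-\theta(t,m_x)$ has local maxima $(t_N,x^N)$ with $(t_N,m_{x^N})\to(\bar t,\bar m)$. At these points,
$$\partial_tV^N=\partial_t\theta,\qquad ND_iV^N=\nabla_z\frac{\delta\theta}{\delta m}(x_i^N),\qquad\mathcal L_NV^N\le\mathcal L_N[\theta(t,m_x)]=\mathfrak L\theta+O(1/N).$$
Passing to the limit in (1.1) gives the subsolution inequality. The supersolution inequality is symmetric. ∎

## 5. The game of Delarue and Lavigne

### 5.1 Statement

We consider the $N$-player game of [DL, §5] with deterministic coefficients and non-degenerate, uncontrolled volatility. Let $E=\mathbb R^d$ and $\sigma^0=0$. Let $\sigma_t$ be independent of $x$ and satisfy (A1), and let $c_t$ be a Lipschitz matrix-valued function. The states are
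$$X^i_t=\eta^i+\int_0^tc_s\psi^i_s\,ds+\int_0^t\sigma_s\,dW^i_s,\qquad\mu_t=m_{X_t}.$$
The $\eta^i$ are independent of each other and of the noises, with a common compactly supported law $m_0$. A deterministic affine drift, as allowed in [DL], can be removed by variation of constants.

All controls are progressively measurable in the filtration generated by all the $\eta^i$ and $W^i$. Nature chooses $\zeta=(\zeta^i)$, and thereby the measure $\mathbb Q$ with density $\mathcal E_T(\sum_i\int\zeta^i\cdot dW^i)$. Write
$$\|\psi^i\|_{\mathbb Q}^2=\mathbb E^{\mathbb Q}\int_0^T|\psi^i_t|^2dt,\qquad\|\psi\|_{\mathbb Q}^2=\frac1N\sum_i\|\psi^i\|^2_{\mathbb Q}.$$
Nature may use any $\zeta$ for which $\mathbb Q$ is a probability measure and $\|\zeta\|_{\mathbb Q}<\infty$. The agents use a convex class of controls that contains the bounded ones and is square integrable under every such $\mathbb Q$. The class in [DL] has these properties.

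Let $\ell,f^*\in C^\infty(\mathbb R^d)$ have Hessians between $\vartheta I$ and $\vartheta^{-1}I$ for some $\vartheta>0$. Agent $i$ minimizes $\mathcal R^i$ and Nature maximizes $\mathcal J$, where
$$\mathcal R^i=\mathbb E^{\mathbb Q}\Big[g(X^i_T,\mu_T)+\int_0^T\ell(\psi^i_t)\,dt\Big],\qquad\mathcal J=\mathbb E^{\mathbb Q}\Big[G(\mu_T)+\frac1N\sum_i\int_0^T\big(\ell(\psi^i_t)-f^*(\zeta^i_t)\big)dt\Big].$$
Thus $N\mathcal J$ is Nature's true reward in [DL] when $\int h(x,m)\,m(dx)=G(m)$. The choice $f^*=\frac12|\cdot|^2$ gives the relative entropy penalty. An *$\varepsilon$-equilibrium* is a pair $(\psi,\zeta)$ from which no agent can lower $\mathcal R^i$, and Nature cannot raise $\mathcal J$, by more than $\varepsilon$.

Let $\ell^*$ and $f$ be the Legendre transforms of $\ell$ and $f^*$. Let $V^N$ and $U$ correspond to the Hamiltonian
$$H(t,p)=\ell^*(-c_t^\top p)-f(\sigma_t^\top p),$$
which satisfies the conditions in (A2) and (A3). For the statements on equilibria we assume:

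**(P)** We have $g=\delta G/\delta m$, with $[g(\cdot,m)]_{\max(k,2)}\le L$ and
$$|g(0,m)-g(0,m')|+[g(\cdot,m)-g(\cdot,m')]_k\le L\,d_k(m,m').$$
The function $g$ is convex in $x$, and $G$ is displacement convex: $x\mapsto G(m_x)$ is convex for every $N$.

For a fixed $\mu$, consider the zero-sum problem with $N=1$ and terminal cost $g(\cdot,\mu)$. The proof below constructs its saddle point, which is unique by strict convexity of $\ell$ and $f^*$. Following [DL], $\mu^*$ is a *robust mean-field equilibrium* if it is the law of $X_T$ under Nature's measure at the saddle point for $\mu=\mu^*$. We write $(\psi^*,\zeta^*)$ for the profile made of $N$ independent copies of this saddle point, and $\mathbb Q^*$ for its measure.

**Theorem C.**

(a) *If $G$ is $d_k$-Lipschitz, then $|\inf_\psi\sup_\zeta\mathcal J-U(0,m_0)|\le Cr_N$.*

(b) *Assume (P), and let $N$ be large. There is a $CN^{-2}$-equilibrium. Every $\varepsilon$-equilibrium with $\varepsilon\le1$ satisfies*
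$$|\mathcal J(\psi,\zeta)-U(0,m_0)|\le C(\varepsilon+r_N).$$

(c) *Assume in addition that $G$ is flat concave, and let $\mu^*$ be a robust mean-field equilibrium. Then $(\psi^*,\zeta^*)$ is a $Cr_N^2$-equilibrium. Every $\varepsilon$-equilibrium with $\varepsilon\le1$ satisfies*
$$\|\psi-\psi^*\|_{\mathbb Q}^2+\|\zeta-\zeta^*\|^2_{\mathbb Q}\le C(\varepsilon+r_N^2).$$

(d) *There is an example satisfying (P), with a unique robust mean-field equilibrium $\mu^*$, in which every sequence of $\varepsilon_N$-equilibria with $\varepsilon_N\to0$ satisfies*
$$\liminf_N\ \mathbb E^{\mathbb Q}d_1(\mu_T,\mu^*)>0.$$

Part (a) is optimal in the same sense as Theorem A, because $c=\sigma=I$ and $\ell=f^*=\frac12|\cdot|^2$ give $H=0$. In (c), the relative entropy of $\mathbb Q$ with respect to $\mathbb Q^*$ equals $\frac N2\|\zeta-\zeta^*\|^2_{\mathbb Q}$. It is therefore bounded uniformly in $N$ when $2k>d$ and $\varepsilon=O(1/N)$.

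### 5.2 Proof

**Part (a).** Put $p^i_t=ND_iV^N(t,X_t)$, and define the bounded feedbacks
$$\hat\psi^i_t=\nabla\ell^*(-c_t^\top p^i_t),\qquad\hat\zeta^i_t=\nabla f(\sigma_t^\top p^i_t).$$
Itô's formula under $\mathbb Q$ gives
$$\mathcal J(\psi,\zeta)=\mathbb EV^N(0,\eta)+\frac1N\sum_i\mathbb E^{\mathbb Q}\int_0^T(\mathsf a^i_t-\mathsf n^i_t)\,dt,\tag{5.1}$$
where
$$\mathsf a^i=\ell(\psi^i)+c\psi^i\cdot p^i+\ell^*(-c^\top p^i)\ge0,$$
$$\mathsf n^i=f^*(\zeta^i)-\sigma\zeta^i\cdot p^i+f(\sigma^\top p^i)\ge\tfrac\vartheta2|\zeta^i-\hat\zeta^i|^2.$$
These vanish when $\psi^i=\hat\psi^i$ and $\zeta^i=\hat\zeta^i$, respectively.

Against any $\psi$, the reply $\hat\zeta$ gives $\mathcal J\ge\mathbb EV^N(0,\eta)$. Conversely, the feedback $\hat\psi$ is bounded and locally Lipschitz for $t<T$, so it defines a control $\psi^N$. This control gives $\mathcal J(\psi^N,\zeta)\le\mathbb EV^N(0,\eta)$ for every $\zeta$. Hence $\inf\sup\mathcal J=\mathbb EV^N(0,\eta)$. Theorem A and (2.4) give (a).

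**Part (b).** Given $(\psi,\zeta)$ and another profile $\psi'$, put $\Delta=\psi'-\psi$, $b_i^2=1+\mathbb E^{\mathbb Q}|X^i_T|^2$, and
$$\mathcal A_i=\mathbb E^{\mathbb Q}\int_0^T\big(c_t^\top\nabla_xg(X^i_T,\mu_T)+\nabla\ell(\psi^i_t)\big)\cdot\Delta^i_t\,dt.$$
Let $\rho_i(s)$ be the change in $\mathcal R^i$ when agent $i$ alone moves to $\psi^i+s\Delta^i$, where $0<s\le1$.

By (P), $|g(x,m)-g(x,m')|\le L(1+|x|)d_1(m,m')$. Moving one particle by $z$ moves the empirical measure by at most $|z|/N$. Convexity and Taylor's formula therefore give
$$\mathcal J(\psi',\zeta)-\mathcal J(\psi,\zeta)\ge\frac1N\sum_i\mathcal A_i+\frac\vartheta2\|\Delta\|_{\mathbb Q}^2,\tag{5.2}$$
$$\rho_i(s)\le s\mathcal A_i+Cs^2\|\Delta^i\|_{\mathbb Q}^2+\frac{Csb_i}N\|\Delta^i\|_{\mathbb Q},\tag{5.3}$$
$$\rho_i(1)\ge\mathcal A_i+\Big(\frac\vartheta2-\frac CN\Big)\|\Delta^i\|_{\mathbb Q}^2-\frac{Cb_i}N\|\Delta^i\|_{\mathbb Q}.\tag{5.4}$$

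*Existence.* Take $\psi=\psi^N$ and $\zeta=\hat\zeta$. By (5.1), Nature's control is optimal. Under $\mathbb Q$, the drift of $X^j$ is $-D_pH(t,p^j)$. Differentiating (1.1) gives
$$\partial_tp^i+\mathcal L_Np^i-\sum_jD_pH(t,p^j)\cdot D_jp^i=0.$$
So $p^i_t$ is a bounded $\mathbb Q$-martingale. Its terminal value is $\nabla_xg(X^i_T,\mu_T)$, because the terminal datum is $C^{1,1}$ and $DV^N$ is thus continuous up to $T$.

Since $\nabla\ell(\psi^i)=-c^\top p^i$, we obtain $\mathcal A_i=0$ for every $\Delta$. The $b_i$ are bounded, so (5.4) gives $\rho_i(1)\ge-CN^{-2}$ for large $N$. By (5.2), this pair is also a saddle point of $\mathcal J$. The same construction solves the one-agent problem.

*Arbitrary equilibria.* Let $(\psi,\zeta)$ be an $\varepsilon$-equilibrium. Use $\rho_i(s)\ge-\varepsilon$ in (5.3), with a small fixed $s$. Apply Young's inequality and average over $i$. This gives
$$\frac1N\sum_i\mathcal A_i\ge-\frac\vartheta4\|\Delta\|_{\mathbb Q}^2-\mathsf e,\qquad\mathsf e=C\varepsilon+\frac C{N^2}\big(1+\|\psi\|_{\mathbb Q}^2+\|\zeta\|_{\mathbb Q}^2\big).\tag{5.5}$$
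Combined with (5.2), it yields, for every $\psi'$,
$$\mathcal J(\psi,\zeta)+\frac\vartheta4\|\psi'-\psi\|_{\mathbb Q}^2\le\mathcal J(\psi',\zeta)+\mathsf e.\tag{5.6}$$

Since $G$ is Lipschitz and $\ell,f^*$ are coercive,
$$\mathcal J(0,\zeta)\le C-\tfrac\vartheta4\|\zeta\|_{\mathbb Q}^2,\qquad\mathcal J(\psi,\zeta)\ge\mathcal J(\psi,0)-\varepsilon\ge-C.$$
Taking $\psi'=0$ in (5.6) shows that $\|\psi\|_{\mathbb Q}^2+\|\zeta\|_{\mathbb Q}^2\le C$ for large $N$. Hence $\mathsf e\le C(\varepsilon+N^{-2})$.

Taking $\psi'=\psi^N$ in (5.6) gives $\mathcal J(\psi,\zeta)\le\inf\sup\mathcal J+\mathsf e$. Nature's $\varepsilon$-optimality gives $\mathcal J(\psi,\zeta)\ge\inf\sup\mathcal J-\varepsilon$. Now apply (a).

**Part (c).** Let
$$v^*=G(\mu^*)+\mathbb E^{\mathbb Q^*}\int_0^T\big(\ell(\psi^{*,1}_t)-f^*(\zeta^{*,1}_t)\big)dt.$$
Flat concavity gives $G(m)\le G(\mu^*)+\langle g(\cdot,\mu^*),m-\mu^*\rangle$. Apply the one-agent version of (5.1) to each agent. It remains valid when $\zeta^i$ depends on all the noises. For every $\zeta$ we get
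$$\mathcal J(\psi^*,\zeta)\le v^*-\tfrac\vartheta2\|\zeta-\zeta^*\|_{\mathbb Q}^2.\tag{5.7}$$

Under $\mathbb Q^*$, the terminal states for $\psi^*$ are independent with law $\mu^*$, which has all moments. By (P),
$$|G(m)-G(\mu^*)-\langle g(\cdot,\mu^*),m-\mu^*\rangle|\le L\,d_k(m,\mu^*)^2.$$
At $m=\mu_T$ the linear term has mean zero. So (2.4) gives $\mathcal J(\psi^*,\zeta^*)\ge v^*-Cr_N^2$.

At $(\psi^*,\zeta^*)$, the quantity $\mathcal A_i$ would vanish if $\mu_T$ were replaced by $\mu^*$, by the martingale argument in (b). Hence (P) and (2.4) give $|\mathcal A_i|\le Cr_N\|\Delta^i\|_{\mathbb Q^*}$. Together with (5.4) and (5.7), this shows that $(\psi^*,\zeta^*)$ is a $Cr_N^2$-equilibrium. Together with (5.2), it shows that $\mathcal J(\psi,\zeta^*)\ge v^*-Cr_N^2$ for every $\psi$.

For an $\varepsilon$-equilibrium $(\psi,\zeta)$, we then obtain from (5.6) with $\psi'=\psi^*$ and from (5.7) that
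$$v^*-Cr_N^2-\varepsilon\le\mathcal J(\psi,\zeta)\le v^*-\tfrac\vartheta4\|\psi-\psi^*\|_{\mathbb Q}^2-\tfrac\vartheta2\|\zeta-\zeta^*\|_{\mathbb Q}^2+\mathsf e.$$
This proves (c). Comparison with (b) also shows that $v^*=U(0,m_0)$.

**Part (d).** Take $d=k=1$, $T=2$, $\sigma=1$, $\eta^i=0$ and $\ell=f^*=\frac12|\cdot|^2$. Let $c_t=\sqrt6\,(1-t)_+$, so that $\int_0^2c_t^2\,dt=2$. Write $\bar m$ for the mean of $m$, and put
$$\Gamma(z)=\log\cosh2z,\qquad G(m)=\Gamma(\bar m),\qquad g(x,m)=\Gamma'(\bar m)\,x.$$
Assumption (P) holds.

For a fixed $\mu$, put $p=\Gamma'(\bar\mu)$. The one-agent saddle point is $\psi_t=-c_tp$, $\zeta_t=p$. The total drift is $\int_0^2(1-c_t^2)p\,dt=0$. So the terminal law is $\mathcal N(0,2)$ for every $\mu$, and $\mu^*=\mathcal N(0,2)$ is the unique robust mean-field equilibrium.

In the $N$-agent game, let Nature play $\zeta^i_t=\operatorname{sign}(\bar\mu_1)\mathbf 1_{t>1}$, with $\operatorname{sign}0=1$. The agents' controls have no effect after time $1$. By Jensen's inequality, for every $\psi$,
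$$\mathcal J\ge\Gamma(1)-\tfrac12>\tfrac45.$$
Hence every $\varepsilon$-equilibrium has $\mathcal J\ge\frac45-\varepsilon$.

On the other hand, at such an equilibrium (5.5) with $\psi'=0$ and $\vartheta=1$ gives
$$\tfrac34\|\psi\|_{\mathbb Q}^2\le\sqrt2\,\big(\mathbb E^{\mathbb Q}\,\Gamma'(\bar\mu_T)^2\big)^{1/2}\|\psi\|_{\mathbb Q}+\mathsf e.$$
Since $\Gamma(z)+\Gamma'(z)^2\le10|z|$, it follows that
$$\tfrac45-\varepsilon\le\mathcal J\le\mathbb E^{\mathbb Q}\Gamma(\bar\mu_T)+\tfrac12\|\psi\|_{\mathbb Q}^2\le C\big(\mathbb E^{\mathbb Q}|\bar\mu_T|+\mathsf e\big).$$
Finally, $|\bar\mu_T|\le d_1(\mu_T,\mu^*)$, and $\mathsf e\to0$ along the sequence. This proves (d). ∎
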